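# Gravitating vortices: the sharp existence theorem and compact moduli spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine exactly when the gravitating vortex equations on a compact Riemann surface are solvable, for every genus, divisor, volume and positive coupling constant. Besides the Bradlow bound and, on the sphere, GIT polystability, there is exactly one further obstruction: an explicit upper bound on the volume. This disproves a conjecture of Álvarez-Cónsul, Garcia-Fernandez, García-Prada, Pingali and Yao. We then compactify the moduli space by solutions with cusps. When an explicit weight $\epsilon$ is positive and avoids finitely many values, we identify the result with Hassett's space of $\epsilon$-weighted stable curves or with the GIT quotient of binary forms.

## 1. Introduction

Let $\Sigma$ be a compact connected Riemann surface of genus $\gamma$, and put $\chi=2-2\gamma$. Let $\boldsymbol\phi\neq0$ be a holomorphic section of a line bundle $L$, with divisor $D=\sum n_jp_j$ of degree $N>0$. Put $m=\max n_j$ and fix $\alpha,\tau>0$. A *gravitating vortex* of volume $V$ is a Kähler form $\omega$ of volume $V$ and a Hermitian metric $h$ on $L$ such that

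$$
iF_h+\tfrac12(|\boldsymbol\phi|_h^2-\tau)\,\omega=0,\qquad
S_\omega+\alpha(\Delta_\omega+\tau)(|\boldsymbol\phi|_h^2-\tau)=c. \tag{GV}
$$

Here $S_\omega$ is the Gauss curvature, $\Delta_\omega$ is the nonnegative Laplacian, and $c=2\pi(\chi-2\alpha\tau N)/V$. The equations were introduced in [2]. They describe the $SU(2)$-invariant Kähler–Yang–Mills metrics on a rank two bundle over $\Sigma\times\mathbb P^1$. For $c=0$ they are the Einstein–Bogomol'nyi equations for cosmic strings.

### Previous results

The Bradlow bound $V>4\pi N/\tau$ is necessary, and is assumed in the following list. A divisor on $\mathbb P^1$ is *polystable* if $m<N/2$, or if $D=\frac N2(p+p')$ with $p\ne p'$.

* **(K1)** If $\gamma=0$ and a solution exists, then $D$ is polystable ([1, Theorem 1.3], building on [3, 4]).
* **(K2)** If $\gamma=0$, $c\ge0$ and $D$ is polystable, then a solution exists (Yang [6]; Garcia-Fernandez, Pingali and Yao [5]).
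* **(K3)** A solution exists if $\gamma\ge2$ and $c+\alpha\tau^2\le0$ [3, Theorem 6.1]. A solution also exists if $\gamma\ge1$, $2\alpha\tau m<1$, and a further inequality holds, which is automatic for $V>8\pi N/\tau$ [1, Theorem 1.4].
* **(K4)** If $\gamma\geq1$, or if $D$ has at least three distinct points, there is at most one solution of volume $V$ [1, Theorem 1.1].

Pingali and Yao [8] have since proved uniqueness for the Kähler–Yang–Mills equations in higher dimensions. To my knowledge the existence results above have not been improved. In [1, Remark 5.9] it is conjectured that for $\gamma\ge1$ the Bradlow bound alone is sufficient.

### New results

**Theorem A.** *The equations (GV) have a solution of volume $V$ if and only if the following three conditions hold.*

1. $V>4\pi N/\tau$.
2. *If $\gamma=0$, then $D$ is polystable.*
3. *If $2\alpha\tau m>1$, then*
$$V<V_*:=\frac{8\pi\alpha m^2\,(2\alpha\tau N-\chi)}{(2\alpha\tau m-1)^2}.$$

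*The solution is unique, except that for $D=\frac N2(p+p')$ on $\mathbb P^1$ it is unique up to the automorphisms fixing $p$ and $p'$.*

The necessity of condition 3 and the sufficiency of conditions 1–3 throughout the range $c<0$ are new. The conjecture of [1] is therefore true exactly when $2\alpha\tau m\le1$. For example, one vortex on a torus with $\alpha\tau=1$ exists precisely for $4\pi<\tau V<16\pi$. The two-point uniqueness statement supplies the case left open by (K4); see [3, Conjecture 5.5] and [7].

To interpret condition 3, put

$$
a=2\alpha\tau,\qquad v=\frac{\tau V}{4\pi},\qquad \lambda=-\frac{2c}{\tau}=\frac{aN-\chi}{v},\qquad
\epsilon=a-\sqrt{a\lambda}\quad(\text{for }\lambda>0).
$$

Condition 3 says that $am\le1$ or $(am-1)^2<a\lambda m^2$. **For $c<0$ it is equivalent to $\epsilon m<1$.** Thus, by [15], for $c<0$ and $\epsilon>0$ a gravitating vortex exists exactly when $\Sigma$ has a conformal metric of constant curvature with positive cone angles $2\pi(1-\epsilon n_j)$ at the points $p_j$.

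The same weight governs the moduli space. A *nodal pair* $(C,D)$ is a compact connected curve $C$ of arithmetic genus $\gamma$, with at most nodes, and an effective divisor $D$ of degree $N$ on its smooth locus $C^\circ$. It is *$\epsilon$-stable* if $\epsilon m\le 1$ and $\epsilon N_X>\chi(X)$ for every component $X$ of $C^\circ$, where $N_X=\deg D|_X$. These pairs are the points of Hassett's projective variety $\overline M_{\gamma,(\epsilon,\dots,\epsilon)}/S_N$ [9].

Fix $\gamma,N,\alpha,\tau$ and $V>4\pi N/\tau$, and hence $c$. A *gravitating vortex on $(C,D)$* is a solution of (GV) on $C^\circ$ with divisor $D$, complete and of finite area, such that $|\boldsymbol\phi|_h^2\to\tau$ at the nodes. Let $\overline{\mathcal M}$ be the set of their isomorphism classes.

A *collapse* $\pi:C'\to C$ is a continuous map that is an orientation-preserving diffeomorphism over $C^\circ$, and whose fibre over each node is a node or a simple closed curve. A sequence in $\overline{\mathcal M}$ *converges* if, after pushing forward by suitable collapses, the metrics and the functions $|\boldsymbol\phi|_h^2$ converge in $C^\infty_{\rm loc}(C^\circ)$.

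**Theorem B.**

1. *Suppose $c<0$, $0<\epsilon<1$, $\epsilon N>\chi$ and $1/\epsilon\notin\{1,\dots,N\}$. A nodal pair carries a gravitating vortex if and only if it is $\epsilon$-stable, and the vortex is unique. The resulting map*
$$\overline{\mathcal M}\longrightarrow\overline M_{\gamma,(\epsilon,\dots,\epsilon)}/S_N$$
*is a homeomorphism.*
2. *Suppose $\gamma=0$, and either $c\ge0$, or $c<0$ and $\epsilon N<2$. Then no singular curves occur, and $\overline{\mathcal M}\to S^N\mathbb P^1/\!\!/SL(2,\mathbb C)$ is a homeomorphism.*

Part 1 realizes the link with Hassett's spaces suggested in the introduction of [1]. Part 2 proves the compactness expected in [5] and, at the level of topological spaces, the identification in [3, Conjecture 5.6]. For $\epsilon\ge1$ there are no solutions on smooth curves. Theorem B does not treat the finitely many remaining wall values of $\epsilon$, or the range $\epsilon\le0$, which occurs only for $\gamma\ge2$. Theorem A has no such restrictions.

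### Method

A Pohozaev-type conservation law shows that existence can be lost only when $\epsilon n_j=1$ for some $j$. This gives existence for $\epsilon m<1$. If a solution had $\epsilon m>1$, we could deform it to infinite volume with $\epsilon$ fixed, and the limit would violate the Cohn-Vossen inequality. Theorem B follows from Theorem A by gluing and compactness.

From the literature on (GV) we use only (K1)–(K4). Lemmas 2.1 and 3.1 adapt computations of [5] and [3], and are proved here. The use of Cheeger–Gromov limits for this problem comes from [5].

## 2. A priori estimates

Put $g=\tau g_\omega$, $\Phi=|\boldsymbol\phi|_h^2/\tau$ and $u=\log\Phi$. Let $R$ be twice the Gauss curvature of $g$, and let $\Delta=\operatorname{div}\nabla$. A subscript $0$ on $\Delta$ or $\nabla$ refers to the flat metric of the coordinate in use.

A *solution* with parameters $(a,\lambda)$ on a Riemann surface is a smooth conformal metric $g$ and a function $\Phi$, locally of the form $|\phi|^2e^q$ with $\phi$ holomorphic and $q$ smooth, such that

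$$\Delta q=\Phi-1,\qquad R=a(\Delta\Phi+1-\Phi)-\lambda. \tag{2.1}$$

We allow $\Phi\equiv0$, since it can occur in limits. A *closed solution* is a solution on a compact connected surface with $\Phi\not\equiv0$ and divisor of degree $N>0$. These are exactly the solutions of (GV), and their area is $4\pi v$.

Away from the zeros of $\Phi$, the equations read

$$\Delta u=\Phi-1,\qquad a\Delta(\Phi-u)=R+\lambda. \tag{2.2}$$

The function $P=\Phi|\nabla u|^2$ is smooth, since $P=4e^{q-w}|\phi'+\phi q_z|^2$ when $g=e^w|dz|^2$. As $\Delta\Phi=P+\Phi(\Phi-1)$, we have

$$R+\lambda=aP+a(1-\Phi)^2. \tag{2.3}$$

For a closed solution, integration gives

$$\int\Phi=4\pi(v-N),\qquad \lambda v=aN-\chi. \tag{2.4}$$

We will also use cylindrical coordinates. Write $z=e^{t+i\vartheta}$, $g=e^W(dt^2+d\vartheta^2)$ and $\Psi=W+a(\Phi-u)$. Then (2.2) becomes

$$\Delta_0u=(\Phi-1)e^W,\qquad \Delta_0\Psi=\lambda e^W. \tag{2.5}$$

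If the solution extends over $z=0$, where its divisor has multiplicity $n\ge0$, then as $t\to-\infty$,

$$e^W\to0,\quad\nabla_0W\to(2,0),\quad\nabla_0u\to(2n,0),\quad\nabla_0\Psi\to(2-2an,0). \tag{2.6}$$

A bar denotes the average over $\vartheta$.

**Lemma 2.1** (compare [5] for $c\geq0$). *A closed solution satisfies $\Phi<1$, $aP\le\lambda+3$ and $-\lambda<R\le a+3$.*

*Proof.* The strong maximum principle for $u$ gives $\Phi<1$. Bochner's formula and (2.2) give, away from $D$,

$$\Delta P=2\Phi\,|(\nabla^2u+du\otimes du)^\circ|^2+\Phi(1-\Phi)^2+(R+5\Phi-3)P,$$

where $\circ$ denotes the trace-free part. By continuity, $\Delta P\ge(R-3)P$ everywhere. At a maximum of $P$ we therefore have $R\le3$. Now use (2.3). ∎

**Lemma 2.2.** *Let $(e^{w_k}|dz|^2,\Phi_k)$ be solutions on the unit disc, with $w_k$, $\Phi_k$ and the parameters uniformly bounded. A subsequence converges in $C^\infty_{\rm loc}$ to a solution. If the limit has $\Phi\not\equiv0$, the divisors converge.*

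*Proof.* Let $q_k$ be the Green potential with $\Delta_0q_k=(\Phi_k-1)e^{w_k}$. It is bounded in $C^{1,1/2}_{\rm loc}$. Since the disc is simply connected, $\Phi_k=|\phi_k|^2e^{q_k}$ with $\phi_k$ holomorphic and locally uniformly bounded. We also have

$$\Delta_0(w_k+a_k\Phi_k)=(\lambda_k-a_k(1-\Phi_k))e^{w_k}.$$

Elliptic estimates applied alternately to these two equations bound all derivatives. The last assertion is Hurwitz's theorem. ∎

On a complete surface with $|R|\le C$, every point $x$ is the centre of a *chart*. By this we mean a holomorphic immersion of the unit disc that pulls the metric back to $e^w|dz|^2$, with $|w|$ bounded in terms of $C$. To construct one, pull $g$ back by $\exp_x$ to a small ball and solve $\Delta\sigma=R$ with zero boundary values. Then $\sigma$ is bounded, $e^\sigma g$ is flat, and the exponential map of this flat metric gives the chart. By path lifting, the image of $\{|z|<r\}$ contains a ball about $x$ of radius comparable to $r$.

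Consequently, for closed solutions with bounded parameters and $a$ bounded away from $0$, all derivatives of $R$ and $\Phi$ are uniformly bounded. If the unit balls about chosen base points have area bounded below, the injectivity radii there are bounded below [12]. A subsequence then has a smooth pointed Cheeger–Gromov limit, which is a complete solution with $\Phi\le1$ and $P$ bounded.

We also use a standard barrier estimate. Suppose that $R\ge-C$, $0\le H\le M$ and $\Delta H\ge\kappa H$ on a relatively compact ball $B(x,r)$, where $\kappa>0$. Comparison with $\cosh(\mu\operatorname{dist}(x,\cdot))$ gives

$$H(x)\le M/\cosh(\mu r),\qquad\mu=\mu(C,\kappa)>0. \tag{2.7}$$

**Lemma 2.3.** *Consider closed solutions with $\lambda>0$, $a\le\delta^{-1}$, $a-\lambda\ge\delta$ and $v-N\ge\delta$. The following hold, with constants depending only on $\delta>0$.*

1. *No limit in charts has $\Phi\equiv0$.*
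2. *The injectivity radius at the points of $D$ is bounded below.*
3. *$1-\Phi\le Ce^{-\mu\operatorname{dist}(\cdot,D)}$ for some $\mu>0$.*

*Proof.* (1) Suppose $\Phi_k\to0$ in charts centred at $x_k$. By Lemma 2.2 and the identity theorem, applied along chains of charts, $\Phi_k\to0$ uniformly on $B(x_k,r)$ for every fixed $r$. By (2.3), $R_k\ge\delta/2$ there for large $k$. If $r$ is large, the Bonnet–Myers argument shows that this ball is the whole surface, and Gauss–Bonnet bounds its area. Thus $\int\Phi_k\to0$, contradicting (2.4).

(2) By (1) and Lemma 2.2, the number of zeros in $\{|z|\le\frac12\}$ in any chart is at most some constant $M$. Take a chart centred at $p\in D$. For $y$ near $p$, lift a minimal geodesic from $y$ to $p$. This maps the preimages of $y$ in $\{|z|\le\frac14\}$ injectively to preimages of $p$ in $\{|z|\le\frac12\}$. So the chart is at most $M$-to-one on a disc of fixed size. Hence $B(p,1)$ has area bounded below, and [12] applies.

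(3) By (1) and Hurwitz's theorem, $\Phi$ has a positive lower bound at distance at least $1$ from $D$. On that set $-u$ is bounded and $\Delta(-u)=1-e^u\ge\kappa(-u)$. Apply (2.7). ∎

## 3. The linearized equations

Vary $g$ to $e^{s\rho}g$ and $\Phi$ to $e^{sf}\Phi$. The linearization of (2.2) at $s=0$ is

$$\Delta f=\Phi f-(1-\Phi)\rho,\qquad \Delta\big(\rho-a(1-\Phi)f\big)=\lambda\rho. \tag{3.1}$$

**Lemma 3.1** (compare [3, Lemma 6.3]). *Consider a complete connected solution of finite area, with $\Phi\not\equiv0$ and with $\Phi,P$ bounded. Suppose $\varphi$ and $f$ are bounded together with all their derivatives, and that $\rho=\Delta\varphi$ and $f$ satisfy (3.1). Then $\nabla\varphi$ is a real holomorphic vector field vanishing on $D$, and $\langle J\nabla\varphi,\nabla\Phi\rangle=0$. If $\nabla\varphi=0$, then $f=0$.*

*Proof.* Completeness and finite area justify integration by parts. Put $I=\int(1-\Phi)f\rho$. Multiply the first equation in (3.1) by $f$ and the second by $\varphi$, and also integrate $I$ by parts directly. This gives

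$$I=\int|\nabla f|^2+\Phi f^2,\qquad aI=\int\rho^2+\lambda|\nabla\varphi|^2,\qquad I=\int\langle f\nabla\Phi-(1-\Phi)\nabla f,\nabla\varphi\rangle .$$

Set

$$Z=|\nabla f+(1-\Phi)\nabla\varphi|^2+\Phi\big(f-\langle\nabla u,\nabla\varphi\rangle\big)^2+\Phi\langle\nabla u,J\nabla\varphi\rangle^2 .$$

Expanding and using (2.3), we find $a\int Z=aI-2aI+\int(R+\lambda)|\nabla\varphi|^2$. Bochner's formula gives $2\int|(\nabla^2\varphi)^\circ|^2=\int\rho^2-R|\nabla\varphi|^2$. Adding,

$$\int 2|(\nabla^2\varphi)^\circ|^2+aZ=0 .$$

So $\nabla\varphi$ is holomorphic and $Z=0$. In particular $|\nabla u||\nabla\varphi|=|f|$. Since $|\nabla u|\to\infty$ at $D$, the field vanishes there. The other assertions follow from $Z=0$. ∎

**Proposition 3.2.** *Let $D=n[0]+n[\infty]$ on $\mathbb P^1$. Every solution is rotationally symmetric, and any two with the same $(a,v)$ differ by a dilation. After a dilation, a solution is invariant under $z\mapsto1/z$.*

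*Proof.* The symmetry follows from Matsushima's argument, as in [3]. Differentiating the pullbacks of the solution by dilations gives a solution of (3.1) with $\rho=\operatorname{div}\partial_t$. We have $\int\rho=0$ and $\rho(0)=2$. Write $\rho=\Delta\varphi$. By Lemma 3.1, $J\nabla\varphi$ is a nonzero, divergence-free holomorphic field that vanishes at $0$ and $\infty$ and preserves $\Phi$. It is therefore a Killing field and a multiple of $\partial_\vartheta$.

Use $s=\frac12\int_{-\infty}^te^W\in(0,v)$ as a coordinate, and write $'=d/ds$. Put $x=u_t/2$ and $\ell=e^W/4$. By (2.5) and (2.6),

$$x'=\Phi-1,\qquad \ell'=1-an+\lambda s-axx',\qquad u'=x/\ell .$$

Hence $\ell=Q-ax^2/2$, where $Q(s)=an^2/2+(1-an)s+\lambda s^2/2$. It follows that

$$\frac{x''}{1+x'}=\frac{x}{Q-ax^2/2},\qquad x(0)=n,\quad x(v)=-n .$$

Here $1+x'>0$, and the right side is strictly increasing in $x$ on the interval where its denominator is positive. So the difference of two solutions has no positive interior maximum, and $x$ is unique.

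The function $x$ determines $\Phi$, $\ell$ and $dt=ds/2\ell$, hence the solution up to translation in $t$. Applying this to the pullback by $z\mapsto1/z$ proves the last assertion. ∎

Until the end of Section 5, fix $(\Sigma,D)$, with $D$ polystable if $\gamma=0$. Let

$$\mathcal E\subset\{(a,v):a>0,\ v>N\}$$

be the set of parameters for which a solution exists.

**Proposition 3.3.** *The set $\mathcal E$ is open.*

*Proof.* Given a solution $(g,\Phi)$, we seek $(e^\rho g,e^f\Phi)$ for nearby parameters $(\tilde a,\tilde v)$. We treat $\tilde\lambda$ as a further unknown. The equations are

$$\Delta f+\Phi-1=(\Phi e^f-1)e^\rho,\qquad \int e^\rho=4\pi\tilde v,$$
$$R-\Delta\rho=\tilde a\big(\Delta(\Phi e^f)+(1-\Phi e^f)e^\rho\big)-\tilde\lambda e^\rho .$$

On Hölder spaces, the derivative in $(f,\rho,\tilde\lambda)$ is Fredholm of index zero, because its principal part is triangular with Laplacians on the diagonal. An element of the kernel satisfies $\int\rho=0$ and (3.1), with a constant $\dot\lambda$ added to the right side of the second equation. Integration gives $\dot\lambda=0$, so Lemma 3.1 applies.

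If $\gamma\ge1$ or $D$ has at least three points, no nonzero holomorphic vector field vanishes on $D$. The kernel is then zero, and the implicit function theorem applies.

In the two-point case, use Proposition 3.2 and work with functions invariant under $z\mapsto1/z$. This involution reverses $z\partial_z$, so the invariant kernel is zero, and the same argument applies. ∎

## 4. A conservation law and the loss of compactness

**Lemma 4.1.** *For a solution on $\mathbb C$ with divisor $n[0]$, where $n\ge0$, we have for all $t$*

$$\overline{(\Psi_t^2-\Psi_\vartheta^2)-a\lambda(u_t^2-u_\vartheta^2)-2\lambda e^W}=4\Theta(n),\qquad \Theta(n):=(1-an)^2-a\lambda n^2. \tag{4.1}$$

*Proof.* Any smooth $H$ satisfies $\frac d{dt}\overline{H_t^2-H_\vartheta^2}=2\overline{H_t\Delta_0H}$. By (2.5), the derivative of the left side of (4.1) is

$$2\lambda\,\overline{e^W\big(\Psi_t+a(1-\Phi)u_t-W_t\big)}=0 .$$

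The constant is computed from (2.6). ∎

**Lemma 4.2.** *Let $\lambda>0$. Consider a complete solution of finite area on $\mathbb C$, with $\Phi\le1$ and $P$ bounded. Then $\Phi\not\equiv0$. If its divisor is $n[0]$ with $n\geq0$, then $\epsilon n=1$.*

*Proof.* If $\Phi\equiv0$, the surface is a noncompact simply connected space form, which has infinite area. So suppose the divisor is $n[0]$.

*Step 1: asymptotics.* Since $R$ is bounded, $\Delta_0e^W\ge-Ce^{2W}$. The area is finite, so the mean value inequality [14, Lemma 4.3.2] gives $e^W\to0$ uniformly as $t\to+\infty$. Thus each of the functions $H=W$ and $H=u$ is bounded above on $\{t\ge0\}$, and $\Delta_0H$ is integrable and tends to $0$ uniformly.

We claim that $\nabla_0H\to(\beta_H,0)$ uniformly, for some $\beta_H\le0$. First, $\overline H_{tt}$ is integrable, so $\overline H_t$ has a limit $\beta_H$. This limit is nonpositive because $H$ is bounded above.

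Next let $H_1$ be the convolution of $\mathbf 1_{t>0}\,\Delta_0(H-\overline H)$ with $\frac1{2\pi}\log|1-e^{-|t|+i\vartheta}|$. This is the Green kernel of the cylinder for functions of zero average. The kernel and its gradient are integrable, so $H_1$ and $\nabla_0H_1$ tend to $0$.

The function $H-\overline H-H_1$ is harmonic on $\{t>0\}$ and has zero averages. Its $L^1$ norm on circles is $O(1+t)$, because $H$ is bounded above and $\overline H=O(1+t)$. Its Fourier series therefore contains only decaying modes. This proves the claim.

*Step 2: both limits vanish.* Completeness forces $\beta_W=0$. Also $|\nabla_0\Phi|^2=\Phi Pe^W\to0$ at both ends. Integrating $\overline W_{tt}=-\overline{Re^W}$ and using (2.1) gives

$$2=\int_{-\infty}^{\infty}\overline{(a(1-\Phi)-\lambda)e^W}\,dt .$$

Hence $a>\lambda$. If $\beta_u<0$, then $\Phi\to0$, so $R>0$ for large $t$ by (2.3). Then $\overline W_t$ decreases to $0$ and is eventually positive. This contradicts $W\to-\infty$, so $\beta_u=0$.

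*Step 3: conclusion.* We now have $\nabla_0\Psi\to0$, and (4.1) gives $\Theta(n)=0$. By (2.5), $\overline\Psi_t$ increases strictly from $2-2an$ to $0$. Thus $an>1$, and $\Theta(n)=0$ becomes $an-1=n\sqrt{a\lambda}$. ∎

**Proposition 4.3.** *Let $(a,v)$ be a limit of points of $\mathcal E$. Suppose that $a>0$, $v>N$, $\lambda>0$, and $\epsilon n_j\ne1$ for all $j$. Then $(a,v)\in\mathcal E$.*

*Proof.* Write the corresponding metrics as $g_k=e^{\rho_k}g_*$ for a fixed conformal metric $g_*$. Let $x_k$ be a maximum point of $\rho_k$. Since the areas converge, $\rho_k(x_k)$ is bounded below. We pass to subsequences freely.

Suppose $\rho_k(x_k)$ is bounded above. Then $\Delta_{g_*}\rho_k$ is bounded by Lemma 2.1, so $\rho_k$ is bounded by Harnack's inequality. Lemma 2.2 gives a limiting solution. By (2.4) it has $\Phi\not\equiv0$, so its divisor is $D$.

Suppose instead that $\rho_k(x_k)\to\infty$. Choose a coordinate disc about $\lim x_k$ that contains at most one point of $D$. Rescale by $z=z(x_k)+e^{-\rho_k(x_k)/2}y$. On discs exhausting $\mathbb C$ we have $g_k=e^{w_k}|dy|^2$, with

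$$w_k\le C,\qquad w_k(0)\ge-C,\qquad|\Delta_0w_k|\le C .$$

Harnack's inequality and Lemma 2.2 give a limiting solution on $\mathbb C$. Either $\Phi\equiv0$, or after a translation its divisor is $n[0]$, where $n$ is $0$ or one of the $n_j$.

In particular the unit balls about $x_k$ have area bounded below. So there is a complete pointed limit $X$, of finite area. The rescaled coordinate discs converge to a holomorphic isometric embedding $\mathbb C\hookrightarrow X$. By uniformization, either this embedding is onto, or $X=\mathbb C\cup\{\infty\}$. The first case is excluded by Lemma 4.2, since $\epsilon n\ne1$.

In the second case the convergence is global. Hence $\gamma=0$, and $\Phi\not\equiv0$ by (2.4). The limiting divisor is $n[0]+(N-n)[\infty]$. Evaluating (4.1) at both poles gives

$$0=\Theta(N-n)-\Theta(n)=a(N-2n)\big((a-\lambda)N-2\big)=a\lambda(N-2n)(v-N).$$

So $n=N/2$. Since $D$ is polystable and has a point of multiplicity $N/2$, the limiting pair is isomorphic to $(\Sigma,D)$. Thus $(a,v)\in\mathcal E$. ∎

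## 5. Proof of Theorem A

Conditions 1 and 2 are necessary by (2.4) and (K1). Uniqueness follows from (K4) and Proposition 3.2. Assume conditions 1 and 2 from now on.

**Necessity of condition 3.** Suppose $(a,v)\in\mathcal E$ violates it. Then $am>1$. This implies $\lambda>0$; on the sphere, use $aN\ge2am>2$. Hence $\epsilon m\ge1$.

For fixed $a$, the weight $\epsilon$ is strictly increasing in $v$. By Proposition 3.3 we may increase $v$ slightly and assume that

$$\epsilon m>1,\qquad\epsilon n_j\ne1\ \text{ for all }j.$$

Then $\epsilon N>\chi$, again using $N\geq2m$ on the sphere.

Keep this $\epsilon$ fixed, and put $b_0=\sqrt{a\lambda}$. For $0<b\le b_0$ define

$$a(b)=\epsilon+b,\qquad\lambda(b)=\frac{b^2}{\epsilon+b},\qquad v(b)=\frac{a(b)N-\chi}{\lambda(b)} .$$

This path starts at the given parameters when $b=b_0$, and its weight is constantly $\epsilon$. Since $\lambda(b)\le b$, we have

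$$a(b)-\lambda(b)\ge\epsilon,\qquad v(b)-N\ge\frac{\epsilon N-\chi}{b}>0 .$$

By Propositions 3.3 and 4.3, the whole path lies in $\mathcal E$.

Let $b\to0$, and take as base point a zero $p$ of multiplicity $m$. By Lemma 2.3 there is a complete pointed limit $X$ with parameters $(\epsilon,0)$ and $\Phi\not\equiv0$. Its divisor has multiplicity at least $m$ at $p$. It is noncompact because $v(b)\to\infty$.

By (2.3), $R\ge0$ on $X$ and $R(p)>0$. By the theorems of Cohn-Vossen and Huber [13], a complete noncompact surface with nonnegative, not identically zero, curvature is conformal to $\mathbb C$ and satisfies $\int_XR\le4\pi$. Put $p$ at the origin. Integrating the second equation of (2.2) over $\{|z|<e^t\}$, including the contributions of the zeros, gives for almost every $t$

$$2\pi\epsilon\,\frac d{dt}\overline{\Phi-u}\ \le\ \int_XR-4\pi\epsilon m\ \le\ 4\pi(1-\epsilon m)<0 .$$

Thus $\overline{\Phi-u}\to-\infty$. This is impossible, since $\Phi-\log\Phi\ge1$.

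**Sufficiency.** The case $\lambda\le0$ is (K2). The remaining parameters satisfying conditions 1 and 3 form the set

$$\mathcal U=\{(a,v):\ a>\max(0,\chi/N),\ \ N<v<v_*(a)\}.$$

Here $v_*(a)=\infty$ if $am\le1$, and $v_*(a)=am^2(aN-\chi)/(am-1)^2$ otherwise. In the latter case, since $\chi m\le N$,

$$(am-1)^2(v_*-N)=am(2N-\chi m)-N>0 .$$

So $v_*$ is continuous with values in $(N,\infty]$, and $\mathcal U$ is connected. On $\mathcal U$ we have $\epsilon n_j<1$ for all $j$. Hence $\mathcal E\cap\mathcal U$ is open and closed in $\mathcal U$, by Propositions 3.3 and 4.3.

It remains to see that $\mathcal E\cap\mathcal U$ is nonempty. For $\gamma\ge1$ this follows from (K3). For $\gamma=0$, (K2) gives a solution with $a=2/N$, and Proposition 3.3 gives one with $a>2/N$. Its parameters lie in $\mathcal U$ by the necessity just proved. Therefore $\mathcal U\subset\mathcal E$. ∎

The proof of Proposition 4.3 also describes the limit $V\uparrow V_*$. There is no solution at $V_*$, so a complete plane of finite area splits off, carrying a zero of multiplicity $m$.

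## 6. Gravitating vortices on nodal curves

In this section $\lambda>0$, except at the very end.

We use two standard descriptions of convergence $(C_k,D_k)\to(C,D)$ in Hassett's space. They reduce to the corresponding facts for the Deligne–Mumford space [10, 11] by adding auxiliary marked points.

* **Collapsing.** There are collapses $C_k\to C$ under which the complex structures converge in $C^\infty_{\rm loc}(C^\circ)$ and the divisors converge.
* **Plumbing.** Up to isomorphism, $C_k$ is obtained from $C$ by two operations. The complex structure is changed outside fixed neighbourhoods of $D$ and the nodes, by an amount tending to $0$ in $C^\infty$. Each node $\{zz'=0\}$, with $|z|,|z'|<1$, is replaced by $\{zz'=t_k\}$, where $t_k\to0$ and $t_k=0$ is allowed. Moreover $D_k\to D$.

A *plumbing sequence* is a sequence of the second kind, for any nodal pair. A pair is *rigid* if no nonzero holomorphic vector field on the normalization of $C$ vanishes on $D$ and over the nodes. Every $\epsilon$-stable pair with $\epsilon>0$ is rigid.

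### 6.1. Cusps

A *cusp solution* is a complete solution on a compact connected surface with a nonempty finite set removed, such that $\Phi\to1$ at the punctures. It satisfies $\Phi\le1$ by the maximum principle. Let

$$g_c=\frac2\lambda\,\frac{|dz|^2}{|z|^2\log^2|z|}$$

be the standard cusp, which has $R=-\lambda$.

**Lemma 6.1.** *At each puncture of a cusp solution on $X$, the functions $u$ and $\log(g/g_c)$ tend to $0$ with all their $g_c$-derivatives. Moreover,*

$$\lambda\operatorname{Area}(X)=4\pi\big(aN_X-\chi(X)\big). \tag{6.1}$$

*Proof.* Near the puncture put $\hat g=e^{a(\Phi-u-1)}g$. Then $\hat g/g\to1$. By (2.2), its curvature satisfies $\hat R=-\lambda e^{-a(\Phi-u-1)}\to-\lambda$.

We use the local Ahlfors–Schwarz lemma (see [16]). If two conformal metrics satisfy $R_1\ge-\lambda-\delta$ and $R_2\le-\lambda+\delta$ on a relatively compact $g_1$-ball of radius $r$, then $g_2\le(1+o(1))g_1$ at its centre, as $r\to\infty$ and $\delta\to0$. Both $\hat g$ and $g_c$ are complete at the puncture, so this applies in both directions and gives $g/g_c\to1$.

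Lemma 2.2, applied in charts for $g_c$, gives the convergence of derivatives. To obtain (6.1), integrate (2.1) and (2.2) and use Gauss–Bonnet. The boundary terms on short horocycles tend to $0$. ∎

### 6.2. Gluing

**Proposition 6.2.** *Let $(g,\Phi)$ be a gravitating vortex on a rigid nodal pair $(C,D)$, possibly smooth, and let $(C_k,D_k)$ be a plumbing sequence. For large $k$ there are gravitating vortices on $(C_k,D_k)$, with the same $(a,\lambda)$, that converge to $(g,\Phi)$ smoothly on compact subsets of $C^\circ$.*

*Proof. Step 1: approximate solutions.* Define $(g_k,\Phi_k)$ on $C_k^\circ$ as follows.

* Where the complex structure changes, keep $\Phi$ and the area form.
* Near a point $z=0$ of $D$ of multiplicity $n$, let $F_k$ be the monic polynomial whose zeros are the nearby points of $D_k$. Multiply $\Phi$ by $|F_k(z)/z^n|^{2\beta}$, where $\beta$ is a fixed cutoff equal to $1$ near $0$.
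* At a node, let $h_k$ be the complete metric with $R=-\lambda$ on the smooth part of $\{zz'=t_k\}$. It converges locally smoothly to $g_c$. On the band $T_k\le-\log|z|\le2T_k$, which has fixed $g_c$-width, interpolate from $(g,u)$ to $(h_k,0)$. Do the same for $z'$, and use $(h_k,0)$ beyond the bands.

Let $T_k\to\infty$ sufficiently slowly. The error

$$E_k=\big(\Delta u_k-\Phi_k+1,\ \ a\Delta(\Phi_k-u_k)-R_k-\lambda\big)$$

extends smoothly over $D_k$, and tends to $0$ uniformly by Lemma 6.1.

*Step 2: the equation.* We seek a solution $(e^\rho g_k,e^f\Phi_k)$ with $\rho=\sigma+a(f-\Phi_k(e^f-1))$. For $\xi=(f,\sigma)$, equations (2.2) become

$$\Delta\xi=\big((\Phi_ke^f-1)e^\rho-(\Phi_k-1),\ \lambda(e^\rho-1)\big)-E_k .$$

With $\Lambda=\operatorname{diag}(1,\lambda)$, this has the form

$$(\Delta-\Lambda)\xi=B(\Phi_k)\xi+\mathcal Q(\Phi_k,\xi)-E_k .$$

Here $B$ is a matrix of polynomials with $B(1)=0$, and $\mathcal Q$ is smooth and vanishes to second order at $\xi=0$. Write $B_k=B(\Phi_k)$.

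On bounded continuous functions, $\Delta-\Lambda$ has a right inverse $G_k$ of norm at most $\max(1,1/\lambda)$. This follows from the maximum principle, using Dirichlet problems on an exhaustion if $C_k$ is singular. Setting $\xi=G_k\eta$, we must solve

$$(1-B_kG_k)\eta=\mathcal Q(\Phi_k,G_k\eta)-E_k. \tag{6.2}$$

*Step 3: a uniform inverse.* Since $B_k$ has compact support, $B_kG_k$ is a compact operator. It therefore suffices to prove that $\|\eta\|_\infty\le C\|(1-B_kG_k)\eta\|_\infty$ for large $k$.

If this fails, then along a subsequence there are $\eta_k$ of norm $1$ with $\eta_k-B_k\xi_k\to0$, where $\xi_k=G_k\eta_k$. The $\xi_k$ are bounded, and $\|B_k\xi_k\|_\infty\to1$. Outside a large fixed compact subset of $C^\circ$, the matrices $B_k$ are uniformly small. So a subsequence of $\xi_k$ converges locally to a nonzero bounded solution $(f,\sigma)$ on $C^\circ$ of

$$\Delta f=\Phi f-(1-\Phi)\rho,\qquad\Delta\sigma=\lambda\rho,\qquad\rho=\sigma+a(1-\Phi)f .$$

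Its derivatives are bounded, by elliptic estimates in charts. Apply Lemma 3.1 on each component, with $\varphi=\sigma/\lambda$. The holomorphic field $\nabla\varphi$ vanishes on $D$ and is bounded in the cusp metric. Its coefficient is thus $O(|z|\,|\log|z||)$ at each puncture, so it extends and vanishes there. Rigidity gives $\nabla\varphi=0$. Hence $f=\rho=\sigma=0$, a contradiction.

*Step 4: conclusion.* The contraction principle now solves (6.2), with $\|\xi\|_\infty\le C\|E_k\|_\infty\to0$. Elliptic estimates give smoothness and local smooth convergence. The new metric is complete and has finite area. Near any remaining node we have $\Delta f=(e^f-1)e^\rho$, so $\Delta f^2\ge f^2$. By (2.7), $f\to0$ there, as required. ∎

**Lemma 6.3.** *If a cusp solution on $\mathbb C$ has divisor of degree $N'$, then $\epsilon N'\ge1$.*

*Proof.* If the divisor has at most one point, apply Lemmas 6.1 and 4.2. Otherwise write it as $\sum n_j[y_j]$ with $|y_j|<1$, and suppose that $\epsilon N'<1$.

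Take an elliptic curve $T$ with a point $o$ and a local coordinate $z$ at $o$. Give $T\setminus\{o\}$ its complete metric with $R=-\lambda$, and set $\Phi=1$ there. Joining $o$ to $\infty\in\mathbb P^1$ gives a gravitating vortex on a rigid nodal pair.

Plumbing by $z=ty$ produces the same curve $T$, with divisor $D_t=\sum n_j[z=ty_j]$. By Proposition 6.2, the pairs $(T,D_t)$ carry solutions whose diameters tend to infinity as $t\to0$. In particular these parameters satisfy the Bradlow bound.

By Theorem A, the pair $(T,N'[o])$ carries a solution with the same parameters. Applying Proposition 6.2 to it gives solutions on $(T,D_t)$ of bounded diameter. This contradicts (K4). ∎

### 6.3. Compactness

**Proposition 6.4.** *Let $0<\lambda<a$. Every sequence of closed solutions with fixed $\gamma,N,a,v$ has a subsequence that converges to a gravitating vortex on a nodal pair.*

*Proof.* By Lemma 2.3(2) and [12], points of small injectivity radius are far from $D_k$. By Lemma 2.3(3) and the derivative bounds,

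$$\Phi_k\to1\ \text{ and }\ R_k\to-\lambda\quad\text{as the injectivity radius tends to }0,\ \text{uniformly in }k. \tag{6.3}$$

Take a pointed limit $X_1$ based at points of $D_k$. If it is compact, we are done. Otherwise it is complete, with finite area and bounded curvature. Its injectivity radius therefore tends to $0$ at infinity, and $\Phi\to1$ there by (6.3). By Huber's theorem [13], it is a compact Riemann surface with finitely many punctures. Thus it is a cusp solution.

Suppose that, along a subsequence, there are points with injectivity radius bounded below whose distances from all earlier base points tend to infinity. Take a further limit based at these points, and repeat. Each limit is a cusp solution. By (6.1) their areas have a fixed positive lower bound, since $N_X\in\{0,\dots,N\}$ and $\chi(X)\in\mathbb Z$. So the process stops, with a finite disjoint union $X$ of limits.

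Let $X^\delta$ be obtained from $X$ by cutting off the cusps along horocycles of length $\delta$. For small $\delta$ and large $k$, it embeds almost isometrically in $\Sigma_k$, and its image contains $D_k$. By construction, the supremum of the injectivity radius on the complement tends to $0$ as $k\to\infty$ and then $\delta\to0$.

We claim that each component $Y$ of this complement is an annulus. By (6.3), $R_k$ is close to $-\lambda$ on $Y$. By Lemma 6.1, a collar of each boundary circle is close to a piece of the standard cusp, with $Y$ on the thin side. Keep the unit neighbourhood of $Y$, and attach to each boundary circle, by interpolation, the expanding end of the hyperbolic cusp $\mathbb H/\mathbb Z$.

The result is a complete oriented surface $\hat Y$ with $-2\lambda\le R\le-\lambda/2$ that deformation retracts to $Y$. The set $Y$ lies in a single component of the thin part of $\hat Y$. By the Margulis lemma [17], the fundamental group of that component has infinite cyclic image in $\pi_1(\hat Y)$. Hence $\pi_1(Y)\cong\mathbb Z$, which proves the claim.

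These annuli pair off the cusps of $X$. After passing to a subsequence, the pairing is independent of $k$. Joining paired punctures gives a connected nodal curve $C$ of arithmetic genus $\gamma$ with $C^\circ=X$. The divisors converge to a divisor of degree $N$ by Lemma 2.2. Collapsing the core circles of the annuli, with $\delta\to0$ slowly, gives the required convergence. ∎

### 6.4. Proof of Theorem B

**Part 1.** Since $\epsilon>0$, we have $\lambda<a$. For smooth curves, existence and uniqueness follow from Theorem A. On the sphere, note that $\epsilon m<1$ and $\epsilon N>2$ imply $m<N/2$.

*Stability is necessary.* Let a singular pair $(C,D)$ carry a gravitating vortex. No component of $C^\circ$ is $\mathbb C^*$ without zeros, by (6.1). No component is $\mathbb C$ with at most one point of $D$, by Lemma 4.2 and the hypothesis on $1/\epsilon$. So the pair is rigid, and $\epsilon N_X>\chi(X)$ for every component with $\chi(X)\le0$.

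For components $X\cong\mathbb C$, Lemma 6.3 and the same hypothesis give $\epsilon N_X>1$. Finally, smooth all the nodes while keeping $D$ fixed. Proposition 6.2 gives a closed solution, so $\epsilon m<1$ by Theorem A. Thus $(C,D)$ is $\epsilon$-stable.

*Existence.* Let $(C,D)$ be $\epsilon$-stable. Choose smooth $\epsilon$-stable pairs converging to it. By Proposition 6.4, a subsequence of their solutions converges to a gravitating vortex on some pair $(C',D')$. This pair is $\epsilon$-stable by the previous step, and it is also a limit of the subsequence in Hassett's space. That space is Hausdorff, so $(C',D')\cong(C,D)$.

*Uniqueness.* Given two gravitating vortices on $(C,D)$, apply Proposition 6.2 to both, with the same plumbing sequence of smooth curves. The resulting closed solutions coincide by (K4). Hence so do their limits.

*Topology.* If gravitating vortices converge, their pairs converge, by the collapsing description and Lemma 2.2. If the pairs converge, the vortices converge, by the plumbing description, Proposition 6.2 and uniqueness.

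**Part 2.** Suppose first that $\lambda>0$. Then $\lambda<a$, because $\lambda v=aN-2<av$. For a singular nodal curve of genus zero, $C^\circ$ has at least two components isomorphic to $\mathbb C$. If it carried a vortex, Lemma 6.3 would give $\epsilon N\ge2$. So only smooth curves occur, and $\overline{\mathcal M}$ is compact by Proposition 6.4.

If $\lambda\le0$, then $R\ge0$ by (2.3). A complete noncompact surface with $R\ge0$ has infinite area, so again only smooth curves occur. On these, $0<R\le a+3$. Klingenberg's theorem bounds the injectivity radius below, as observed in [7] for $c=0$. The area is fixed, so $\overline{\mathcal M}$ is compact; limits have $\Phi\not\equiv0$ by (2.4).

In both cases, polystability implies condition 3 of Theorem A. So Theorem A gives a bijection from $\overline{\mathcal M}$ to the set of polystable orbits, which is $S^N\mathbb P^1/\!\!/SL(2,\mathbb C)$. This map is continuous, because normalized uniformizing maps depend continuously on the metric. A continuous bijection from a compact space to a Hausdorff space is a homeomorphism. ∎
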